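\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\nnz}{\mathrm{nnz}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\eps}{\epsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ts}{t_\star}

\title{Betting on the Side: Solving Sparse Zero-Sum Games\\ Below the Matrix-Vector Barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a randomized algorithm that computes an $\eps$-equilibrium of a zero-sum game with payoff matrix $A\in[-1,1]^{n\times d}$ in time
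$\Ot\big(\nnz(A)+\nnz(A)^{4/5}(n+d)^{1/5}\eps^{-2/5}+\poly(1/\eps)\big)$,
for every sparsity pattern. On inputs that are large compared with $1/\eps$, this is the cost of at most $\Ot(\eps^{-2/5})$ sweeps over the nonzero entries. Classical first-order methods take $\Ot(\eps^{-1})$ sweeps, and the optimal method in the matrix-vector product model takes $\widetilde\Theta(\eps^{-2/3})$.

The algorithm has three parts: (1) multiplicative weights with \emph{side bets}, which make the slacks of almost all constraints predictable; (2) a data structure that finds the remaining constraints by sparsifying a query before sketching it; (3) an exact sampler that combines the two and only rarely reads the whole matrix.
\end{abstract}

\tableofcontents

\section{Introduction}

The zero-sum game with payoff matrix $A\in[-1,1]^{n\times d}$ is the problem
\begin{equation}\label{eq:game}
\min_{x\in\Delta^d}\ \max_{y\in\Delta^n}\ y^\top Ax,
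\end{equation}
where $\Delta^k$ is the probability simplex in $\R^k$. A pair $(x,y)\in\Delta^d\times\Delta^n$ is an \emph{$\eps$-equilibrium} if $\max_i[Ax]_i-\min_j[A^\top y]_j\le\eps$. Finding one is a normalized form of approximate linear programming. We study the regime for which first-order methods are designed, in which the input is large compared with $1/\eps$. The natural unit of cost there is one \emph{sweep} over the $\nnz(A)$ nonzero entries, and we ask how many sweeps' worth of time a game requires.

The methods of Nemirovski~\cite{Nem04} and Nesterov~\cite{Nes05} use $\Ot(\eps^{-1})$ sweeps. Variance reduction~\cite{CJST19} lowers this to $\Ot(1+\kappa)$, where
\[
\kappa:=\frac1\eps\sqrt{\frac{n+d}{\nnz(A)}},
\]
which is no gain on very sparse matrices. For dense matrices with $n\ge d$, the ball acceleration method of Carmon, Jambulapati, Jin and Sidford~\cite{CJJS24} costs $\Ot(1+\kappa^{2/3})$ sweeps plus an additive $\Ot(d\eps^{-2})$. More recently, Karmarkar, O'Carroll and Sidford~\cite{KOS26} solved every game with $\Ot(\eps^{-2/3})$ matrix-vector products, and left improvements in runtime as an open direction. Their count matches the lower bound of Kornowski and Shamir~\cite{KS} for deterministic algorithms; see~\cite{WF26} for randomized ones. These results suggest $\nnz(A)\eps^{-2/3}$ as the leading term to hope for on general sparse games.

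We show that an algorithm with access to individual entries does polynomially better, with no assumption on where the nonzeros lie.

\begin{theorem}\label{thm:main}
There is a randomized algorithm that, given $A\in[-1,1]^{n\times d}$ and $\eps,\delta\in(0,1/2]$, returns an $\eps$-equilibrium of~\eqref{eq:game} with probability at least $1-\delta$ in time
\[
\Ot\Big(\nnz(A)\big(1+\kappa^{2/5}\big)+\eps^{-21}\Big)\ \le\ \Ot\Big(\nnz(A)\,\eps^{-2/5}+\eps^{-21}\Big).
\]
\end{theorem}

\begin{table}[h]
\centering\small
\begin{tabular}{@{}lll@{}}
\toprule
Method & Runtime & $n=d$, $\nnz(A)=\Theta(n)$\\
\midrule
Exact gradients \cite{Nem04,Nes05} & $\nnz(A)\eps^{-1}$ & $n\eps^{-1}$\\
Stochastic gradients \cite{GK95} & $(n+d)\eps^{-2}$ & $n\eps^{-2}$\\
Variance reduction \cite{CJST19} & $\nnz(A)(1+\kappa)$ & $n\eps^{-1}$\\
Coordinate methods \cite{CJST20} & $\nnz(A)+\sqrt{\nnz(A)}\,L\eps^{-1}$ & $n\eps^{-1}$\\
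Ball acceleration \cite{CJJS24} & $nd+n(d/\eps)^{2/3}+d\eps^{-2}$ & $n^2$\\
Interior point \cite{LS15} & $(\nnz(A)+\min\{n,d\}^2)\sqrt{\min\{n,d\}}$ & $n^{5/2}$\\
Optimal matrix-vector method \cite{KOS26} & $\nnz(A)\eps^{-2/3}$ for the products alone & $n\eps^{-2/3}$\\
\textbf{Theorem~\ref{thm:main}} & $\nnz(A)(1+\kappa^{2/5})+\eps^{-21}$ & $n\eps^{-2/5}$\\
\bottomrule
\end{tabular}
\caption{Runtimes for~\eqref{eq:game}, up to polylogarithmic factors. Here $L$ is the largest Euclidean norm of a row or column of $A$. The last column is the worst case over sparsity patterns and assumes $n\ge\eps^{-21}$.}\label{tab:main}
\end{table}

Table~\ref{tab:main} compares Theorem~\ref{thm:main} with earlier bounds. To our knowledge, it is the first bound for general sparse games of the form $\Ot(\nnz(A)\eps^{-c}+\poly(1/\eps))$ with $c<2/3$.

The result has three limitations. The additive term is large, and we have not tried to reduce it, so the gain is an asymptotic one for large inputs. We do not treat games in which one player ranges over a Euclidean ball. Finally, we do not know whether the exponent $2/5$ is optimal, or whether time $\Ot(\nnz(A)+\poly(1/\eps))$ is possible.

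\paragraph{Paper organization.}
Section~\ref{sec:related} reviews related work, Section~\ref{sec:overview} explains the ideas, and Section~\ref{sec:notation} fixes notation. Section~\ref{sec:bets} defines and analyzes the dynamics with side bets. Section~\ref{sec:ds} builds the data structure, and Section~\ref{sec:sampler} uses it to run the dynamics quickly. Section~\ref{sec:runtime} proves Theorem~\ref{thm:main}.

\subsection{Related work}\label{sec:related}

\paragraph{Sampling methods for games.}
Our base dynamics is the sampled self-play of Grigoriadis and Khachiyan~\cite{GK95}. The architecture around it follows~\cite{CJJS24}, from which we take four ideas: occasional exact sweeps, approximate tracking of the payoffs between sweeps at dyadic scales, rejection sampling, and the observation that exact sampling keeps the queries to a randomized data structure oblivious. The tracking in~\cite{CJJS24} estimates every payoff to the same accuracy. Ours allows each row an error proportional to its slack, and leaves most rows untouched.

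\paragraph{Matrix-vector complexity.}
The exponent $2/3$ goes back to ball oracle acceleration~\cite{CJJ+20}. It was reached for matrix-vector queries in~\cite{KOS26}, following~\cite{KOS25}; for runtime and parallel depth when one player ranges over a ball, see~\cite{KOS26b}. These works control the movement of the iterates by proximal terms centered at earlier iterates or their averages. Our bets on columns are a device of the same kind. Our bets on rows apply it to the slacks of the constraints.

\paragraph{Interior point methods.}
Dense tall linear programs can be solved in time $\Ot(nd+d^{5/2})$~\cite{BLSS20,BLL+21}. These algorithms follow a path along which few slacks change by a constant factor, and find those slacks by heavy-hitter sketches. We borrow this principle. A sketched row is dense, however, so evaluating such a sketch takes time proportional to the dimension per row of the sketch. Avoiding that cost is the purpose of our data structure, which combines CountSketch~\cite{CCF02}, bit-by-bit decoding~\cite{CM05} and Maurey's sampling argument~\cite{Pis81}. One of our bets is the gradient of a logarithmic barrier. Its role of paying in advance for a later loss resembles the negative-regret technique in online portfolio selection~\cite{LWZ18}.

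\section{Technical overview}\label{sec:overview}

This section is informal and ignores logarithmic factors.

\subsection{Preliminaries}
A sparse embedding reduces~\eqref{eq:game} to finding $z\in\Delta^N$ with $Jz\ge-\eps\one$, where $J$ is skew-symmetric with $m=O(\nnz(A))$ nonzeros. Multiplicative weights keeps weights $q_i\propto\exp(-[Ju]_i)$, where $u$ accumulates samples from $q$ at unit rate, and finishes by time $\tau\approx1/\eps$. Since we allow an additive $\poly(1/\eps)$, the number of steps does not matter. What matters is drawing the samples without updating all $N$ weights.

For rejection sampling it suffices to know upper bounds on the weights that have constant total mass. A row with weight $e^{-\sigma}/N$ can therefore lose $\sigma$ from its score $[Ju]_i$ before we have to notice. We think of $\sigma$ as the slack of the row.

Columns that meet very few rows can be handled directly. The others form a set $H$ of $\poly(1/\eps)$ \emph{heavy} columns, whose weights $q_H$ we know exactly. We cut time into about $T$ windows. At the start of a window we make one sweep and predict that $q_H$ will stay at its average $\bar q_H$ over the previous window. The error of the prediction is $h=\int(q_H-\bar q_H)$, and we must find the rows for which $[Jh]_i$ is comparable to the slack.

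Damping the dynamics gives $\|q_H-\bar q_H\|_1\approx T^{-1/2}$, and hence $\|h\|_1\approx\tau T^{-3/2}$. For $T=\tau^{2/3}$ no row moves by more than a constant, which recovers the familiar exponent. We want a much smaller $T$.

\subsection{Finding the rows that move}
Suppose that only a fraction $\varphi$ of the rows move by as much as their slack. A sketch with $\varphi N$ rows then identifies them. To evaluate the sketch cheaply we replace $h$ by a random vector $\hat h$ with about $k$ nonzeros: we keep the $k$ densest columns and sample $k$ of the others in proportion to $|h_j|$. The sampled columns have at most $m/k$ nonzeros each, so
\[
\E\|J(h-\hat h)\|_2^2\le m\|h\|_1^2/k^2 .
\]
The rate $1/k^2$, in place of the usual $1/k$, is where sparsity helps. The sketch tolerates a total squared error of $\varphi N$, and the resulting query time is $\|h\|_1\sqrt{\varphi Nm}$.

\subsection{Making few rows move}
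Ordinary multiplicative weights gives no useful bound on $\varphi$. We obtain one by letting each row $i$ place a \emph{side bet} $\ell_i$, that is, an extra signed weight on strategy $i$. Let $s_i=[Jq_H]_i$ be the rate at which the row gains slack from the heavy columns. By skew-symmetry, a bet changes the total weight $\|q\|_1$ at rate proportional to $\ell_is_i$. Bets do not harm convergence as long as their total effect on $\|q\|_1$ is bounded above and each row's \emph{cumulative} bet is nonnegative, because the cumulative bets can then be added to the output.

The main bet is proportional to $\ln(\bar s_i/s_i)$, where $\bar s_i$ is the average over the previous window. It lowers the total weight whenever $s_i$ departs from $\bar s_i$. The total weight cannot become negative, so such departures must be rare. The cumulative value of this bet telescopes, but may be slightly negative. A second bet, inversely proportional to the slack accumulated so far, covers the deficit in advance. A third bet keeps $s_i$ nonnegative for almost all rows. Together they give $\varphi\approx T^{-2}$ in an average window.

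\subsection{Putting it all together}
A window costs $m$ for its sweep and $\tau T^{-3/2}\cdot T^{-1}\sqrt{Nm}$ for its queries. The total over all windows is $mT+\sqrt{Nm}\,\tau T^{-3/2}$. This is minimized at $T=(\tau\sqrt{N/m})^{2/5}\approx\kappa^{2/5}$.

\section{Notation and conventions}\label{sec:notation}

\paragraph{General.}
We write $a^+=\max\{a,0\}$ and $a^-=\max\{-a,0\}$, and $e_j$ for a standard basis vector. For $v\in\R^N$ and $H\subseteq[N]$, the vector $v_H\in\R^N$ equals $v$ on $H$ and is zero elsewhere. For $a,b>0$ let $D(a,b)=a\ln(a/b)-a+b$. This function is jointly convex and positively homogeneous, and the identity $D(a,b)=\int_b^a\frac{a-r}{r}\,dr$ gives
\begin{equation}\label{eq:D}
D(a,b)\ge\frac{(a-b)^2}{2\max\{a,b\}}.
\end{equation}

\paragraph{Runtime.}
Arithmetic operations, exponentials, logarithms and uniform random draws take unit time. Matrices are given as lists of nonzero entries, which we sort by row and by column. As is customary we assume $\nnz(A)=\Omega(n+d)$; otherwise read $\nnz(A)+n+d$ for $\nnz(A)$. The notation $\Ot$ hides factors polylogarithmic in the dimensions, $1/\eps$ and $1/\delta$.

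\paragraph{Parameters.}
In Sections~\ref{sec:bets} and~\ref{sec:sampler}, $J\in[-1,1]^{N\times N}$ is skew-symmetric. Let $m_i$ be the number of nonzeros in row $i$, or $1$ if there are none, and let $m=\sum_im_i\ge N$. We set $\Gamma=\lceil C_0\ln(N/(\eps\delta))\rceil$ and $\theta=\eps/\Gamma$, and let $\tau$ be the power of two in $[\Gamma/\theta,2\Gamma/\theta)$. Further,
\[
\eta=\frac1{10^5\,\Gamma\tau^5},\qquad K=\frac\tau\eta,\qquad P=K\tau,\qquad \rho=\frac1{K\tau^2},\qquad\alpha=\frac1{20\Gamma^2}.
\]
The absolute constant $C_0$ is large enough that $\Gamma$ exceeds each of $10^5$, $\ln(20N/\delta)+2$, $\ln(4/\theta)$ and $\log_2(8P)$. The one free parameter $T$ is a power of two with $2\Gamma\le T\le\tau$.

\paragraph{Short rows and heavy columns.}
Row $i$ is \emph{short} if $m_i\le P$ and \emph{long} otherwise. We partition the short rows by the value of $\lfloor\log_2m_i\rfloor$ into at most $\Gamma$ nonempty \emph{classes}. Let $\pi$ be the distribution that picks a uniform class and then a uniform row in it. Thus $\pi_i\ge1/(\Gamma|\cC|)$ for $i$ in class $\cC$, and $\pi_i=0$ for long rows. Column $j$ is \emph{heavy} if $\Pr_{i\sim\pi}[J_{ij}\ne0]>\rho$ and \emph{light} otherwise. The set $H$ of heavy columns has size at most $P/\rho$ and can be computed in time $\Ot(m)$. If there are no short rows, we take $H=\emptyset$ and omit every term involving $\pi$.

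\paragraph{Time.}
Time advances in steps of length $\eta$. Every quantity is defined at multiples of $\eta$ and held constant during the following step, so all integrals over time are finite sums. The interval $[0,T)$ is cut into $T$ \emph{windows} of length $1$. For $t_0\in\{T,2T,4T,\dots\}$ with $t_0<\tau$, the \emph{stage} $[t_0,2t_0)$ is cut into $T$ windows of length $\Delta=t_0/T$. There are at most $\Gamma$ stages, and $\theta\Delta\le1$.

The \emph{reference interval} of a window in a stage is the preceding window, except that for the first window of the stage it is $[0,t_0)$. It has length at least $\Delta$. For a function $f$ of time and $t\ge T$, we write $\bar f(t)$ for the mean of $f$ over the reference interval of the window containing $t$. The symbols $t_0$ and $\Delta$ always refer to the stage of the time under discussion.

\section{Multiplicative weights with side bets}\label{sec:bets}

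The state of the algorithm is a vector $u\in\R^N_{\ge0}$ and a bonus vector $B\in\R^N$ supported on $H$. They define the scores $G=Ju$ and the unnormalized weights
\begin{equation}\label{eq:q}
q_i(t)=\frac1N\exp\big(\theta t-G_i(t)+B_i(t)\big).
\end{equation}
Let $s=Jq_H$. For heavy columns $j$ and short rows $i$, define
\[
f_j=q_j+\frac1N,\qquad g_i=s_i^++\theta,\qquad S_i(t)=1+\int_0^tg_i .
\]
The \emph{column bets} and \emph{row bets} are
\begin{equation}\label{eq:bets}
\mu_j=\frac\alpha\Delta\ln\frac{\bar f_j}{f_j},\qquad
\ell_i=\alpha\left(\frac{T}{S_i(t_0)}\ln\frac{\bar g_i}{g_i}+\frac{2\Gamma}{S_i(t)}+2\Gamma\tau^2\,\one_{\{s_i<0\}}\right).
\end{equation}
For $t<T$ the two logarithmic terms are replaced by zero. Let $L_i(t)=\int_0^t\ell_i$.

\medskip
\noindent\fbox{\parbox{0.97\textwidth}{
\textbf{Algorithm 1: multiplicative weights with side bets.}
Start with $t=0$ and $u=B=0$. While $\|u\|_1<1/\theta$, compute $q$ and the bets from the current state and take the following step.
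\begin{enumerate}[nosep]
\item Draw column $j$ with probability $q_j/\Gamma$, and no column with the remaining probability. If $j$ is drawn, add $\eta\Gamma e_j$ to $u$.
\item Draw $i\sim\pi$, and add $\eta(\mu_j+\ell_iJ_{ij})$ to $B_j$ for every $j\in H$.
\item Increase $t$ by $\eta$.
\end{enumerate}
After the loop, draw $i_1,\dots,i_K\sim\pi$ independently and set $\hat\lambda=\frac1K\sum_kL_{i_k}(t)\,e_{i_k}$.\\
Return $z=(u+\hat\lambda)/\|u+\hat\lambda\|_1$.
}}
\medskip

For the analysis, we also halt the loop and declare failure as soon as $\|q\|_1>3$ or $t=\tau$. Let $\ts$ be the time at which the loop ends. In every step that is taken we have $\|q\|_1\le3$, so $f_j\in[1/N,4]$, $\sum_{j\in H}f_j\le4$ and $g_i\in[\theta,4]$. Both logarithms in~\eqref{eq:bets} are then at most $\Gamma$ in absolute value, and hence
\begin{equation}\label{eq:betsize}
|\mu_j|\le1,\qquad|\ell_i|\le\tau^2/4 .
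\end{equation}
We measure the departure from the reference averages by
\[
\cE(t)=\frac1\Delta\sum_{j\in H}D(f_j,\bar f_j)+\E_{i\sim\pi}\,\frac{T}{S_i(t_0)}D(g_i,\bar g_i)\quad\text{for }t\ge T,
\]
and set $\cE(t)=0$ for $t<T$. This section's main result is the following.

\begin{theorem}\label{thm:dynamics}
With probability at least $1-\delta/2$, Algorithm 1 does not fail and all of the following hold.
\begin{enumerate}[label=(\roman*),nosep]
\item The output satisfies $z\in\Delta^N$ and $Jz\ge-\eps\one$.
\item For all $t\le\ts$ we have $\|q(t)\|_1\le3$, and both $\|J(u(t)-\int_0^tq)\|_\infty$ and $\|Ju_H(t)-\int_0^ts\|_\infty$ are at most $1/20$.
\item $\int_0^{\ts}\big(\cE+\tau^2\,\E_{i\sim\pi}s_i^-\big)\le60\Gamma^2$.
\end{enumerate}
\end{theorem}

We first analyze the bets, then prove the theorem, and then deduce that few rows move.

\subsection{Analysis of the bets}

\begin{lemma}\label{lem:damp}
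Let $t\in[t_0,2t_0]$, let $f$ take values in $[f_{\min},f_{\max}]\subset(0,\infty)$ on $[0,t)$, and let $c_0$ be its mean over $[0,t_0)$. Then
\[
\frac1\Delta\int_{t_0}^t\ln\frac{\bar f}{f}\ge-\ln\frac{f_{\max}}{f_{\min}}
\qquad\text{and}\qquad
\frac1\Delta\int_{t_0}^tf\ln\frac{\bar f}{f}\le c_0-\frac1\Delta\int_{t_0}^tD(f,\bar f).
\]
\end{lemma}
\begin{proof}
The case $t=t_0$ is trivial. Otherwise $[t_0,t)$ consists of $k-1$ full windows and a fraction $\beta\in(0,1]$ of one more. Let $c_1,\dots,c_k$ be the means of $f$ over these pieces, so that $\bar f=c_{r-1}$ on piece $r$. By Jensen's inequality, the first quantity is at least
\[
\sum_{r<k}\ln\frac{c_{r-1}}{c_r}+\beta\ln\frac{c_{k-1}}{c_k}=\ln c_0-(1-\beta)\ln c_{k-1}-\beta\ln c_k\ge-\ln\frac{f_{\max}}{f_{\min}}.
\]
For the second claim, write $f\ln(\bar f/f)=\bar f-f-D(f,\bar f)$. The integral of $(\bar f-f)/\Delta$ telescopes to $c_0-(1-\beta)c_{k-1}-\beta c_k\le c_0$.
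\end{proof}

\begin{lemma}\label{lem:bets}
For every $t\le\ts$, every short row $i$ and every $j\in H$, we have $L_i(t)\ge0$ and $\int_0^t\mu_j\ge-1/20$. Moreover,
\begin{equation}\label{eq:cost}
\int_0^t\Big(\sum_{j\in H}\mu_jq_j+\E_{i\sim\pi}\ell_is_i\Big)\le\frac12-\alpha\int_0^t\big(\cE+\tau^2\,\E_{i\sim\pi}s_i^-\big).
\end{equation}
\end{lemma}
\begin{proof}
\emph{Columns.} By Lemma~\ref{lem:damp}, each stage contributes at least $-\alpha\Gamma$ to $\int\mu_j$. Hence $\int_0^t\mu_j\ge-\alpha\Gamma^2=-1/20$. Now write $\mu_jq_j=\mu_jf_j-\mu_j/N$. Apply the second part of Lemma~\ref{lem:damp} in each stage, noting that the means $c_0$ sum to at most $4$ over $j\in H$. This gives
\begin{equation}\label{eq:colcost}
\int_0^t\sum_{j\in H}\mu_jq_j\le\alpha(4\Gamma+\Gamma^2)-\alpha\int_{\min\{T,t\}}^t\frac1\Delta\sum_{j\in H}D(f_j,\bar f_j).
\end{equation}

\emph{Rows.} Let $\ell_i^0$ be the sum of the first two terms inside the parentheses in~\eqref{eq:bets}. Consider a stage that begins before time $t$. By Lemma~\ref{lem:damp} and $T\Delta=t_0$, the logarithmic term contributes at least $-\Gamma t_0/S_i(t_0)$ to $\int_0^t\ell^0_i$ during this stage. Since $S_i$ is increasing, the term $2\Gamma/S_i$ contributes at least $\Gamma t_0/S_i(t_0)$ during $[t_0/2,t_0)$. These last intervals are disjoint for different stages. Therefore $\int_0^t\ell_i^0\ge0$, and so $L_i(t)\ge0$.

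Next, $s_i=g_i-\theta-s_i^-$ and $\ell_i^0\ge-T\Gamma\ge-\Gamma\tau^2$. It follows that
\[
\frac1\alpha\int_0^t\ell_is_i=\int_0^t\big(\ell_i^0g_i-\theta\ell_i^0-\ell_i^0s_i^--2\Gamma\tau^2s_i^-\big)\le\int_0^t\ell_i^0g_i-\tau^2\int_0^ts_i^- .
\]
We bound the two parts of $\int\ell_i^0g_i$. For the logarithmic part we use Lemma~\ref{lem:damp} in each stage, where now $T\Delta c_0=S_i(t_0)-1<S_i(t_0)$. For the other part, each step has $\eta g_i/S_i\le1$ and thus $\eta g_i/S_i\le2\ln(1+\eta g_i/S_i)$. Summing gives $\int_0^tg_i/S_i\le2\ln(1+4\tau)\le2\Gamma$. Altogether,
\[
\int_0^t\ell_i^0g_i\le\Gamma+4\Gamma^2-\int_{\min\{T,t\}}^t\frac{T}{S_i(t_0)}D(g_i,\bar g_i).
\]
Average over $i\sim\pi$ and add~\eqref{eq:colcost}. The constant is $\alpha(5\Gamma+5\Gamma^2)\le1/2$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:dynamics}}

Let $W=\|q\|_1$, and let $\lambda(t)\in\R^N_{\ge0}$ have entries $\pi_iL_i(t)$ on short rows and zero on long rows. One step multiplies $q_i$ by $e^{\eta\xi_i}$ for a random vector $\xi$. By~\eqref{eq:betsize}, $|\xi_i|\le\theta+\Gamma+1+\tau^2/4\le\tau^2$. Since $q^\top Jq=0$, the conditional mean of $\langle q,\xi\rangle$ given the past is
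\[
\theta W+\sum_{j\in H}\mu_jq_j+\E_{i\sim\pi}\ell_is_i .
\]

\paragraph{Concentration.}
The following processes, stopped at $\ts$, are martingales with at most $K$ increments, each bounded by $6\eta\tau^2$:
\begin{itemize}[nosep]
\item the coordinates of $J(u-\int q)$ and of $Ju_H-\int s$;
\item $\|u\|_1-\int W$;
\item $B_j-\int\mu_j+[J\lambda]_j$ for $j\in H$, where we use $J_{ij}=-J_{ji}$;
\item the sum over steps of $\eta\langle q,\xi\rangle$ minus its conditional mean.
\end{itemize}
There are at most $5N$ of them. By the maximal form of Azuma's inequality, each one ever exceeds $1/20$ in absolute value with probability at most $2\exp(-1/(28800\,\eta\tau^5))\le2e^{-3\Gamma}$. So with probability at least $1-\delta/4$ none of them does. We assume this from now on.

\paragraph{The total weight.}
We use $e^a\le1+a+a^2$ for $|a|\le1$. The quadratic terms add at most $3K\eta^2\tau^4\le1/20$ to $W$ in total. With~\eqref{eq:cost}, this gives for all $t\le\ts$
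\[
W(t)+\alpha\int_0^t\big(\cE+\tau^2\,\E_{i\sim\pi}s_i^-\big)\le1+\theta\int_0^tW+\frac12+\frac1{10}.
\]
The stopping rule ensures $\|u(t)\|_1\le1/\theta+\eta\Gamma$, so $\theta\int_0^tW\le1.1$. The right-hand side is therefore less than $3$. This proves (ii) and (iii), and rules out failure through $W>3$.

\paragraph{Feasibility.}
We claim that $B_j\ge-[J\lambda]_j-1/10$ for every $j\in[N]$ and $t\le\ts$. For heavy $j$ this follows from the martingale bound and $\int\mu_j\ge-1/20$. For light $j$ we have $B_j=0$, while
\[
|[J\lambda]_j|\le\sum_i\pi_iL_i|J_{ij}|\le\rho\tau^3/4\le1/10 .
\]
Substituting the claim and $q_j\le3$ into~\eqref{eq:q} yields
\begin{equation}\label{eq:feas}
[J(u+\lambda)]_j\ge\theta t-\ln(3N)-1/10\qquad\text{for all }j\in[N].
\end{equation}

\paragraph{Termination and output.}
By the minimax theorem and skew-symmetry, some $z^\star\in\Delta^N$ has $Jz^\star\ge0$. As $u+\lambda\ge0$, we get $\langle z^\star,J(u+\lambda)\rangle=-\langle Jz^\star,u+\lambda\rangle\le0$. Averaging~\eqref{eq:feas} against $z^\star$ gives $\theta\ts\le\ln(3N)+1/10<\Gamma\le\theta\tau$. Hence $\ts<\tau$, and the loop ends with $\|u\|_1\ge1/\theta$.

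The vector $\hat\lambda$ is nonnegative with mean $\lambda(\ts)$. Each coordinate of $J\hat\lambda$ is an average of $K$ independent terms bounded by $\tau^3/4$. By Hoeffding's inequality, $\|J(\hat\lambda-\lambda)\|_\infty\le1$ except with probability $2N\exp(-8K/\tau^6)\le\delta/4$. Then~\eqref{eq:feas} gives $J(u+\hat\lambda)\ge-\Gamma\one$. Dividing by $\|u+\hat\lambda\|_1\ge1/\theta$ proves (i). \qed

\subsection{Few rows move}

Call a short row $i$ \emph{touched} once a light column $j$ with $J_{ij}\ne0$ has been drawn. Let $\nu_i=\int_0^{\ts}s_i^-$. Call the row \emph{irregular} if it is ever touched or if $\nu_i\ge1/4$, and \emph{regular} otherwise. Until a row is touched we have $G_i=[Ju_H]_i$, so Theorem~\ref{thm:dynamics}(ii) gives
\begin{equation}\label{eq:track}
\Big|G_i(t)-\int_0^ts_i\Big|\le\frac1{20}.
\end{equation}

A \emph{dyadic interval} has the form $[k2^r,(k+1)2^r)$ with integers $k,r\ge0$. Every window is dyadic. Let $\cI$ be the set of dyadic intervals that lie inside a window of some stage and end by time $\ts$. For $I\in\cI$ inside the window that starts at time $a$, define
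\[
h_I=\int_I(q_H-\bar q_H),\qquad\sigma_i=1+\big(G_i(a)-\theta a\big)^+,\qquad
\varphi_I=\tau^{-2}+\E_{i\sim\pi}\min\Big\{1,\frac{[Jh_I]_i^2}{\sigma_i^2}\Big\}.
\]
The slack $\sigma_i$ depends only on the window.

\begin{proposition}\label{prop:few}
On the event of Theorem~\ref{thm:dynamics}, the irregular rows have $\pi$-measure at most $241\Gamma^2/\tau^2$, and
\[
\sum_{I\in\cI}\varphi_I=\Ot(1),\qquad\sum_{I\in\cI}\|h_I\|_1=\Ot(\tau),\qquad\sum_{I\in\cI}\|h_I\|_1\sqrt{\varphi_I}=\Ot\big(1+\tau T^{-3/2}\big).
\]
\end{proposition}
\begin{proof}
At most $K$ columns are drawn, so the touched rows have measure at most $K\rho=\tau^{-2}$. By (iii), $\E_{i\sim\pi}\nu_i\le60\Gamma^2/\tau^2$. Markov's inequality gives the first claim.

Fix $I\in\cI$ and put $\cE_I=\int_I\cE$. By~\eqref{eq:D} and Cauchy--Schwarz, $\|q_H-\bar q_H\|_1\le4(\sum_{j\in H}D(f_j,\bar f_j))^{1/2}\le4\sqrt{\Delta\cE}$ at each time. Using Cauchy--Schwarz again, and $|I|\le\Delta$, we get the first of the bounds
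\begin{equation}\label{eq:hbound}
\|h_I\|_1\le4\Delta\sqrt{\cE_I},\qquad\|h_I\|_1\le6|I| .
\end{equation}
The second follows from $\|q\|_1\le3$.

Now let $i$ be regular. By~\eqref{eq:track} and $\theta a\le2\Gamma$,
\[
S_i(a)=1+\theta a+\int_0^a(s_i+s_i^-)\le1+\theta a+G_i(a)+0.3\le\sigma_i+4\Gamma+0.3\le6\Gamma\sigma_i .
\]
Let $X=\int_Ig_i/S_i(a)$ and $Y=|I|\,\bar g_i/S_i(a)$. The reference interval lies in $[0,a)$ and is at least as long as $I$. Hence $Y\le1$, and both $\int_Is_i^-$ and $|I|\,\overline{s_i^-}$ lie in $[0,\nu_i]$. Since $[Jh_I]_i=\int_I(s_i-\bar s_i)$ and $s_i=g_i-\theta-s_i^-$, we obtain
\[
|[Jh_I]_i|/\sigma_i\le6\Gamma|X-Y|+\nu_i .
\]
From~\eqref{eq:D} and $\max\{X,Y\}\le1+|X-Y|$ we have $\min\{1,(X-Y)^2\}\le4D(X,Y)$. By convexity and homogeneity of $D$, and $S_i(a)\ge S_i(t_0)$,
\[
D(X,Y)\le\frac1{S_i(a)}\int_ID(g_i,\bar g_i)\le\frac1T\int_I\frac{T}{S_i(t_0)}D(g_i,\bar g_i).
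\]
So the term of row $i$ in $\varphi_I$ is at most $288\Gamma^2D(X,Y)+2\nu_i$. The term of an irregular row is at most $1$. Averaging over $\pi$ gives
\begin{equation}\label{eq:phibound}
\varphi_I\le288\,\Gamma^2\cE_I/T+362\,\Gamma^2/\tau^2 .
\end{equation}

Each time lies in at most $\Gamma$ intervals of $\cI$. Thus $\sum_I\cE_I\le60\Gamma^3$ and $\sum_I|I|\le\Gamma\tau$; also $|\cI|\le2\tau$. The first two sums follow from~\eqref{eq:phibound} and~\eqref{eq:hbound}. For the third, the same bounds and $\Delta\le\tau/T$ give
\[
\|h_I\|_1\sqrt{\varphi_I}=O\big(\Gamma\tau T^{-3/2}\cE_I+\Gamma|I|/\tau\big),
\]
and we sum over $I$.
\end{proof}

\section{A heavy-hitter data structure for sparse matrices}\label{sec:ds}

This section is independent of the previous one. It shows how to find the large entries of $Ch$ quickly when there are few of them and $\|h\|_1$ is moderate.

\begin{theorem}\label{thm:ds}
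Let $C$ be a matrix with entries in $[-1,1]$ and $n'$ rows. Let $m'\ge\max\{n',\nnz(C)\}$ and $\delta'\in(0,1)$. After randomized preprocessing in time $\Ot(m')$, a query $(h,\Phi)$ with $\Phi\ge1$ returns a list of $\Ot(\Phi)$ rows in time
\[
\Ot\big(\nnz(h)+\Phi+\|h\|_1\sqrt{\Phi m'}\big).
\]
Suppose the query is independent of the data structure's randomness and $\sum_i\min\{1,[Ch]_i^2\}\le\Phi$. Then with probability at least $1-\delta'$, the list contains every $i$ with $|[Ch]_i|\ge1$.
\end{theorem}

If $\Phi\ge n'$ we return all rows, and if $h=0$ we return none. So assume $\Phi<n'\le m'$ and $h\ne0$.

\subsection{Sparsifying the query}

Let $k=\lceil\|h\|_1\sqrt{m'/\Phi}\,\rceil$, so that $k\ge\|h\|_1$. Set $p_j=1$ for the $k$ columns of $C$ with the most nonzeros, and $p_j=\min\{1,k|h_j|/\|h\|_1\}$ for the others. Independently for each $j$ with $h_j\ne0$, let $\hat h_j=h_j/p_j$ with probability $p_j$, and $\hat h_j=0$ otherwise.

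The vector $C\hat h$ need not approximate $Ch$ in every coordinate. We only need each large coordinate to stay large with constant probability.

\begin{lemma}\label{lem:sparsify}
Suppose $\sum_l\min\{1,[Ch]_l^2\}\le\Phi$ and $|[Ch]_i|\ge1$, and let $v=C\hat h$. With probability at least $1/120$,
\[
|v_i|\ge\tfrac12,\qquad\sum_l\min\{1,v_l^2\}\le1000\,\Phi,\qquad\nnz(\hat h)\le500k .
\]
\end{lemma}
\begin{proof}
A column with $p_j<1$ has at most $m'/k$ nonzeros and satisfies $|h_j|/p_j=\|h\|_1/k\le1$. Therefore
\[
\E\|v-Ch\|_2^2\le\sum_{j:\,0<p_j<1}\frac{m'}k\cdot\frac{h_j^2}{p_j}\le\frac{m'\|h\|_1^2}{k^2}\le\Phi .
\]
It follows that $\E\sum_l\min\{1,v_l^2\}\le4\Phi$. Also $\E\,\nnz(\hat h)\le2k$. By Markov's inequality, the second and third conditions each fail with probability at most $1/250$.

Write $v_i=[Ch]_i+X$. Here $X$ is a sum of independent centered terms, each bounded by $1$. With $V=\E X^2$ we thus have $\E X^4\le3V^2+V$. Let $M=\E v_i^2=[Ch]_i^2+V\ge1$. Then
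\[
\E v_i^4\le8\big([Ch]_i^4+3V^2+V\big)\le32M^2 .
\]
By the Paley--Zygmund inequality, $\Pr[v_i^2\ge M/4]\ge(3/4)^2/32>1/60$. Finally, $1/60-2/250>1/120$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:ds}}

\paragraph{Preprocessing.}
Sort the nonzero columns by their number of nonzeros, and label the rows by strings of $\beta=\max\{1,\lceil\log_2n'\rceil\}$ bits. A \emph{sketch with $b$ buckets} assigns each row an independent uniform bucket and an independent uniform sign. It has $2\beta$ \emph{counters} per bucket, one for each bit position and bit value. A counter is the signed sum of those rows of $C$ in the bucket whose label has that value in that position.

We store the counters as a sparse matrix, column by column. This takes time $\Ot(m')$, and each column has at most $2\beta b$ nonzeros. We build $R=\lceil240\ln(n'/\delta')\rceil$ independent sketches for each power of two $b\le2\cdot10^5\beta n'$.

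\paragraph{Query.}
Let $b$ be the power of two in $[10^5\beta\Phi,\,2\cdot10^5\beta\Phi)$. For each of the $R$ sketches with $b$ buckets, draw a fresh $\hat h$. If $\nnz(\hat h)>500k$, skip this sketch. Otherwise multiply the counters by $\hat h$. In each bucket, form a label by choosing in each position the bit whose counter is larger in absolute value, and add that row to the list if it exists.

The list has at most $Rb=\Ot(\Phi)$ entries. The time is $\Ot(\nnz(h)+kb)$, which is the claimed bound.

\paragraph{Correctness.}
Fix a row $i$ with $|[Ch]_i|\ge1$ and one sketch, and condition on the event of Lemma~\ref{lem:sparsify}. Another row $l$ with $|v_l|\ge1$ shares the bucket of $i$ with probability at most $1000\Phi/b$. Consider the contribution of the rows $l\ne i$ with $|v_l|<1$ to a fixed counter of that bucket. Its second moment is at most $1000\Phi/b$, so it reaches $1/4$ in absolute value with probability at most $16000\Phi/b$.

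Hence, with probability at least $1-(1000+32000\beta)\Phi/b\ge1/2$, the rows other than $i$ contribute less than $1/4$ in absolute value to each of the $2\beta$ counters. Since $|v_i|\ge1/2$, every bit of the label of $i$ is then decoded correctly. So each sketch reports $i$ with probability at least $1/240$, independently of the others. All $R$ sketches miss it with probability at most $\delta'/n'$, and a union bound over $i$ completes the proof. \qed

\section{Efficient sampling}\label{sec:sampler}

We now implement Algorithm 1.

\begin{theorem}\label{thm:impl}
There is an algorithm that, with probability at least $1-\delta$, returns $z\in\Delta^N$ with $Jz\ge-\eps\one$ in time
\[
\Ot\big(mT+\sqrt{Nm}\;\tau T^{-3/2}+\tau^{21}\big).
\]
\end{theorem}

We keep $u$ and $B$ explicitly, and we store $q_H$ at every step. Since $\nnz(u)\le K$, we can \emph{evaluate} any $G_i$, and hence $q_i$, in time $\Ot(\min\{m_i,K\})$. The main task is the draw in step 1 of Algorithm 1.

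For this we maintain bounds $\hat q_i$ for $i\notin H$, updated at integer times. Each such row is either \emph{watched} or \emph{resting}. Initially the long rows are watched and the short rows are resting. A watched row stays watched forever.

\medskip
\noindent\fbox{\parbox{0.97\textwidth}{
\textbf{Algorithm 2: the sampler.}
\begin{enumerate}[nosep]
\item \emph{At the start $a$ of each window,} evaluate all rows, and set $\hat q_i=e^5\max\{q_i(a),1/N\}$ for resting rows. If $a\ge T$, also compute $\bar s=J\bar q_H$ and start watching every resting row with $\Delta\bar s_i\le-1$. Then, for each class $\cC$, initialize the data structure of Theorem~\ref{thm:ds} on the matrix $(J_{ij}/\sigma_i)_{i\in\cC,\,j\in H}$.
\item \emph{At each other integer time $t$,} take every dyadic interval $I$ in the current window that ends at $t$, and query each class with the vector $2\Gamma h_I$. Evaluate every resting row that is returned, and start watching it if $G_i(t)<G_i(a)-1$.
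\item \emph{At every integer time $t$,} after the above, start watching all resting rows that have been touched. Evaluate all watched rows and set $\hat q_i=q_i(t)$ for them.
\item \emph{To draw a column,} let $p_j=q_j(t)$ for $j\in H$ and $p_j=e^5\hat q_j$ for $j\notin H$. Propose $j$ with probability $p_j/\Gamma$, and nothing with the remaining probability. Evaluate the proposed $j$ and accept it with probability $q_j(t)/p_j$.
\end{enumerate}
}}
\medskip

A query in step 2 also needs a value of $\Phi$. Let $\phi$ be the mean of $\min\{1,(2\Gamma[Jh_I]_i/\sigma_i)^2\}$ over $i\in\cC$. We compute its empirical mean $\hat\phi$ on $O(\tau^2\ln(1/\delta'))$ fresh uniform rows of $\cC$, and use
\[
\Phi=\max\{1,\ |\cC|(2\hat\phi+\tau^{-2})\}.
\]
By a Chernoff bound, with probability at least $1-\delta'$ we have $\phi\le2\hat\phi+\tau^{-2}$ and $\hat\phi\le2\phi+\tau^{-2}$. Since $\phi\le4\Gamma^3\varphi_I$, in that case
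\begin{equation}\label{eq:Phi}
|\cC|\,\phi\le\Phi=\Ot(1+|\cC|\,\varphi_I).
\end{equation}
We take $\delta'=\delta/(8\Gamma\tau)$ here and in Theorem~\ref{thm:ds}. A query \emph{succeeds} if~\eqref{eq:Phi} holds and it returns every $i\in\cC$ with $|[Jh_I]_i|\ge\sigma_i/(2\Gamma)$.

\subsection{Validity of the bounds}

\begin{lemma}\label{lem:valid}
Suppose the event of Theorem~\ref{thm:dynamics} holds and all queries succeed. Then $p\ge q$ and $\|p\|_1\le\Gamma$ at every step, and every watched short row is irregular.
\end{lemma}
\begin{proof}
We first show that $\hat q_i\ge q_i(t)$ at each integer time $t$. This is clear for watched rows and at the start of a window. So let $i$ be resting at a time $t>a$ of the window starting at $a$; in particular, $i$ has not been touched.

Let $t'\le t$ be the last time in this window at which step 2 evaluated $i$, or $t'=a$ if there is none. Then $G_i(t')\ge G_i(a)-1$. The interval $[t',t)$ is a disjoint union of at most $2\Gamma$ dyadic intervals $I$. Each was queried after time $t'$ without returning $i$, so $|[Jh_I]_i|<\sigma_i/(2\Gamma)$. Moreover $(t-t')\bar s_i>-1$ by step 1. Hence $\int_{t'}^ts_i\ge-1-\sigma_i$, and~\eqref{eq:track} gives
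\[
G_i(t)\ge G_i(a)-2.1-\sigma_i .
\]
Since $i\notin H$, we have $B_i=0$ and $e^{\sigma_i}q_i(a)=e\max\{q_i(a),1/N\}$. Using $\theta\Delta\le1$, we conclude that $q_i(t)\le e^{4.1}\max\{q_i(a),1/N\}\le\hat q_i$.

Between consecutive integer times, Theorem~\ref{thm:dynamics}(ii) shows that $\ln q_i$ grows by at most $\theta+3+1/10\le5$ for $i\notin H$. Thus $p\ge q$ at every step. The bounds $\hat q_i$ sum to at most $3$ over watched rows and at most $4e^5$ over resting rows. Hence $\|p\|_1\le3+e^5(3+4e^5)<10^5\le\Gamma$.

Finally, a short row becomes watched for one of three reasons. If it was touched, it is irregular. If $\Delta\bar s_i\le-1$, then $\nu_i\ge1$, because the reference interval has length at least $\Delta$. If it is untouched and $G_i(t)<G_i(a)-1$, then $\nu_i\ge0.9$ by~\eqref{eq:track}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:impl}}

\paragraph{Correctness.}
We use a coupling as in~\cite{CJJS24}. Consider a hybrid process that runs Algorithms 1 and 2 until time $\ts$, with one change: at any step where $p\ge q$ or $\|p\|_1\le\Gamma$ fails, it draws the column directly from the correct distribution.

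Call the randomness used in steps 1 and 2 of Algorithm 2 \emph{private}. Condition on all private randomness and on the trajectory so far. At each step, the hybrid draws column $j$ with probability exactly $q_j/\Gamma$. Its trajectory therefore has the law of Algorithm 1 and is independent of the private randomness.

The matrices and query vectors in Algorithm 2 are functions of the trajectory, and each $\Phi$ depends in addition only on fresh samples. So Theorem~\ref{thm:ds} applies to every query. There are at most $2\Gamma\tau$ queries, and each fails with probability at most $2\delta'$. Thus, with probability at least $1-\delta$, all queries succeed and the event of Theorem~\ref{thm:dynamics} holds.

By Lemma~\ref{lem:valid}, on this event the hybrid never draws directly. It then coincides with the actual algorithm, whose output is correct by Theorem~\ref{thm:dynamics}(i). We bound the runtime on this event, and abort the algorithm if it exceeds the bound.

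\paragraph{Sweeps.}
There are at most $T(\Gamma+1)$ windows, and step 1 takes time $\Ot(m)$ in each. This includes rebuilding a binary tree of partial sums of $\hat q$, which supports proposals and single updates in time $\Ot(1)$. To detect touched rows we read a light column the first time it is drawn, which costs $O(m)$ overall. The total is $\Ot(mT)$.

\paragraph{Watched rows.}
There are at most $m/P$ long rows, and each is evaluated at most $\tau$ times at cost $\Ot(K)$. This costs $\Ot(mK\tau/P)=\Ot(m)$. By Lemma~\ref{lem:valid} and Proposition~\ref{prop:few}, an $\Ot(\tau^{-2})$ fraction of each class is watched. Rows of one class have sizes within a factor of two, so evaluating these rows at most $\tau$ times costs $\Ot(m)$ as well.

\paragraph{Queries.}
Fix $I$ and $\cC$. We obtain $h_I$ from stored prefix sums of $q_H$ in time $O(|H|)$, and $\hat\phi$ in time $\Ot(\tau^2P)$. Every row of $\cC$ has $m_i\le\min\{P,2m/|\cC|\}$. By Theorem~\ref{thm:ds} and~\eqref{eq:Phi}, the query and the evaluation of the returned rows take time
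\[
\Ot\Big(|H|+P+m\varphi_I+\|h_I\|_1\sqrt m+\|h_I\|_1\sqrt{Nm\,\varphi_I}\Big).
\]
We sum over the classes and over $I\in\cI$ using Proposition~\ref{prop:few}. With $\sqrt{Nm}\le m$ and $\tau\sqrt m\le m+\tau^2$, the total is
\[
\Ot\big(\tau|H|+\tau^3P+m+\sqrt{Nm}\,\tau T^{-3/2}\big).
\]

\paragraph{Steps and output.}
Each step updates $G_j$, $B_j$, $q_j$ and $\mu_j$ for all $j\in H$ in time $\Ot(|H|)$, and evaluates one proposal in time $\Ot(K)$. It needs the bet $\ell_i$ of only one short row. We compute this in time $\Ot(KP)$ by replaying the stored history of $q_H$. The $K$ values $L_{i_k}$ in the output are computed in the same way.

The total is $\Ot(K|H|+K^2P)$. Since $K=\Ot(\tau^6)$, $P=K\tau$ and $|H|\le P/\rho=K^2\tau^3$, this is $\Ot(\tau^{21})$. It also dominates the terms $\tau|H|+\tau^3P$ above. \qed

\section{Runtime bounds}\label{sec:runtime}

It remains to choose $T$ and to pass from skew-symmetric matrices to general games.

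\subsection{Symmetric games}

\begin{theorem}\label{thm:sym}
Given a skew-symmetric $J\in[-1,1]^{N\times N}$, we can find $z\in\Delta^N$ with $Jz\ge-\eps\one$, with probability at least $1-\delta$, in time $\Ot(m+m^{4/5}N^{1/5}\eps^{-2/5}+\eps^{-21})$.
\end{theorem}
\begin{proof}
Let $T$ be the smallest power of two that is at least $\max\{2\Gamma,(\tau\sqrt{N/m})^{2/5}\}$. Then $T\le\tau$, since $\tau$ is a power of two, $\tau\ge2\Gamma$ and $N\le m$. For this choice $\sqrt{Nm}\,\tau T^{-3/2}\le mT$. Apply Theorem~\ref{thm:impl} and recall that $\tau=\Ot(1/\eps)$.
\end{proof}

\subsection{General games}

The classical symmetrization~\cite{GKT50} first adds a constant to all payoffs, which destroys sparsity. We carry that constant in two extra variables.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $N=n+d+3$, and write $z=(x,y,p,p',r)\in\R^d\times\R^n\times\R^3$. Define $J$ by
\[
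2Jz=\Big(A^\top y+(p'-r)\one,\ \ -Ax+(r-2p)\one,\ \ 2\,\one^\top y-p',\ \ p-\one^\top x,\ \ \one^\top x-\one^\top y\Big).
\]
This matrix is skew-symmetric, has entries in $[-1,1]$, and has $m=O(\nnz(A))$. Let $\gamma=\eps/200$. By Theorem~\ref{thm:sym}, within the claimed time we find $z\in\Delta^N$ with $2Jz\ge-\gamma\one$.

Put $X=\one^\top x$ and $Y=\one^\top y$. The last three inequalities read $p'\le2Y+\gamma$, $X\le p+\gamma$ and $X\ge Y-\gamma$. Substituting them into the first two blocks gives
\begin{equation}\label{eq:blocks}
Ax\le(r-2X+3\gamma)\one,\qquad A^\top y\ge(r-2Y-2\gamma)\one .
\end{equation}

We next show that $X$ and $Y$ are not small. Since $A^\top y\le Y\one$, we have $r\le3Y+2\gamma$. Since $Ax\ge-X\one\ge-(p+\gamma)\one$, the second block gives $p\le r+2\gamma$, and so $X\le r+3\gamma$. Therefore
\[
1=X+Y+p+p'+r\le3r+3Y+6\gamma\le12Y+12\gamma .
\]
It follows that $X,Y\ge1/12-2\gamma\ge1/14$ and $r\le4Y$. By~\eqref{eq:blocks}, the gap of the pair $(x/X,\,y/Y)$ is at most
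\[
\frac{r+3\gamma}{X}-\frac{r-2\gamma}{Y}=\frac{r(Y-X)}{XY}+\frac{3\gamma}X+\frac{2\gamma}Y\le\frac{7\gamma}X+\frac{2\gamma}Y\le126\gamma\le\eps .
\]
Finally, $m^{4/5}N^{1/5}\eps^{-2/5}=O(\nnz(A)\,\kappa^{2/5})$ and $\kappa=O(1/\eps)$.
\end{proof}

\end{document}
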